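\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[$\Spin(7)$-instantons singular along a surface]{$\Spin(7)$-instantons with singularities along a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed 8-manifold with a $\Spin(7)$-structure. We study instantons on $M$ which are singular along a surface $\Sigma$ and are modelled, transversally to $\Sigma$, on the Fubini--Study connection of $T\PP^2$. We prove that their deformation problem is Fredholm once $\Sigma$ is allowed to move. We then construct such instantons on a compact manifold with holonomy equal to $\Spin(7)$. Their singular surfaces are non-orientable, can have arbitrarily large genus, and survive every small perturbation of the $\Spin(7)$-structure.
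\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Main theorems and their background}
Let $M$ be a closed 8-manifold with a $\Spin(7)$-structure $\Omega$. The 2-forms split as $\Lambda^2_7\oplus\Lambda^2_{21}$, where $\Lambda^2_{21}=\mathfrak{spin}(7)$. A connection $A$ is an \emph{$\Omega$-instanton} if $\pi_7F_A=0$. The instantons in this paper have structure group $SO(3)$.

Write $\R^8=\C\times\C^3$, with coordinates $(y,z)$, $r=|z|$ and
\[
\Omega_0=\tfrac12\omega^2+\mathrm{Re}(dy\wedge dz_1\wedge dz_2\wedge dz_3).
\]
Let $A_0$ be the pull-back under $(y,z)\mapsto[z]$ of the Fubini--Study connection on $\mathfrak{su}(T\PP^2)$. Its curvature $F_0$ takes values in $\mathfrak{su}(3)\subset\Lambda^2_{21}$, so $A_0$ is an instanton on $\{z\neq0\}$.

The group $\Spin(7)$ acts transitively on oriented 2-planes, with stabilizer $U(3)$. Hence, for an oriented plane $\Pi\subset T_pM$, the quotient $T_pM/\Pi$ is a Hermitian vector space. Reversing the orientation of $\Pi$ conjugates this space.

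\begin{definition}\label{def}
Let $\Sigma\subset M$ be a closed surface and $\delta\in(0,1)$. A connection $A$ over $M\setminus\Sigma$ has \emph{Fubini--Study singularities} along $\Sigma$, with rate $\delta$, if $\Sigma$ is covered by $C^{1,\delta}$ charts $h$, defined on balls in $\C\times\C^3$, such that:
\begin{itemize}
\item $h^{-1}(\Sigma)=\{z=0\}$, and along this set $dh$ induces a unitary map $\C^3\to TM/T\Sigma$ for one of the local orientations of $\Sigma$;
\item $h$ is smooth on $\{z\ne0\}$, with $|\nabla^kh|\le C_kr^{1+\delta-k}$ for $k\geq2$;
\item in some gauge, $|\nabla^k(h^*A-A_0)|\le C_kr^{\delta-1-k}$ for $k\ge0$.
\end{itemize}
We call $A$ \emph{regular} if the charts can be chosen smooth.
\end{definition}

Such a connection has finite energy. The quantity $\rho^{-4}\int_{B_\rho(p)}|F_A|^2$ has a positive limit at each $p\in\Sigma$, so no point of $\Sigma$ is removable. Here is our main result.

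\begin{theorem}\label{main}
There is a closed, simply connected 8-manifold $M$ with the following property. Let $d$ be odd and let $e$ be a multiple of $4$, with $0<e<2d$.\\[1mm]
{\bf a.} There are a torsion-free structure $\Omega$ on $M$ with holonomy equal to $\Spin(7)$, and an $\Omega$-instanton with Fubini--Study singularities along a connected non-orientable surface $\Sigma$, where
\[
\chi(\Sigma)=-\tfrac38\,d^2e\,(2d+e).
\]
{\bf b.} Every smooth $\Spin(7)$-structure in a $C^4$-neighborhood of $\Omega$, with or without torsion, has an instanton with Fubini--Study singularities along a surface isotopic to $\Sigma$.
\end{theorem}

The proof combines two general theorems. The linearization of the instanton equation, with gauge fixing, is
\begin{equation}\label{L}
La=(d_A^*a,\ 2\pi_7d_Aa).
\end{equation}
Let $r$ also denote the distance to $\Sigma$. Let $\mathbb K_0$ and $\mathbb K_1$ be the kernels of $L$ and $L^*$ on sections $u$ over $M\setminus\Sigma$ with $r^{-1/2}u\in L^2$.

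\begin{theorem}\label{deform}
Let $\Omega$ be torsion-free, and let $A$ be an $\Omega$-instanton with regular Fubini--Study singularities. Then $\mathbb K_0$ and $\mathbb K_1$ are finite dimensional. There are a $C^4$-neighborhood $\mathcal U$ of $\Omega$, a ball $\mathbb B\subset\mathbb K_0$ about $0$, and a $C^1$ map
\[
\mathrm{ob}:\mathcal U\times\mathbb B\to\mathbb K_1,\qquad \mathrm{ob}(\Omega,0)=0,
\]
with the following property. Each zero $(\Omega',k)$ with $\Omega'$ smooth determines an $\Omega'$-instanton with Fubini--Study singularities, and $(\Omega,0)$ determines $A$. In particular, if $\mathbb K_1=0$, then $A$ persists for all nearby $\Spin(7)$-structures.
\end{theorem}

\begin{theorem}\label{CY}
Let $Y$ be a compact Calabi--Yau 4-orbifold with isolated singular points. Let $W$ be a holomorphic orbibundle of rank $3$, and let $f$ be a section vanishing transversally along a non-empty curve $\Gamma$ in the smooth locus. Suppose that the reflexive sheaf $E=W/\OO f$ is slope stable.\\[1mm]
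{\bf a.} $E$ has a projectively Hermitian Yang--Mills metric whose $SO(3)$-connection has regular Fubini--Study singularities along $\Gamma$.\\[1mm]
{\bf b.} If $H^1(W)=0$ and $H^2(\End W)=0$, then $\mathbb K_1=0$ for this connection.
\end{theorem}

Donaldson and Thomas \cite{DT} proposed to count $\Spin(7)$-instantons; see also \cite{DS}. The main difficulty is non-compactness. By Tian's theorem \cite{Ti}, a limit of instantons is smooth only outside a closed set, and Tian conjectured that its non-removable singularities have codimension at least six. When the holonomy is $SU(4)$, reflexive sheaves give such singularities, by the theorem of Bando and Siu \cite{BS}. Two questions then arise. Do singular instantons exist on a compact manifold with full holonomy, where there is no complex structure to produce them? Do they disappear after a generic perturbation of $\Omega$? The examples with full holonomy that we know of, due to Lewis \cite{Le}, Tanaka \cite{Tan}, Walpuski \cite{Wal} and Galdeano, Platt, Tanaka and Wang \cite{GPTW}, are all smooth. Theorem \ref{main} answers the first question positively and the second negatively.

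The closest earlier work is in lower dimensions. Jacob and Walpuski \cite{JW} constructed Hermitian Yang--Mills metrics on reflexive sheaves as a step towards singular $G_2$-instantons. Wang \cite{W1} computed the indicial roots for a singularity along a circle in dimension seven. In \cite{W2} he showed that the linearization is infinitely obstructed, and that moving the circle can remove this obstruction only for the Fubini--Study model. This is why we use that model. Gutwein and Wang \cite{GW} treat isolated singularities in dimension six. For isolated singularities of sheaves, the analogue of Theorem \ref{CY} {\bf a} is due to Jacob, S\'a Earp and Walpuski \cite{JSW}. Chen and Sun \cite{CS} identify the tangent cones for general reflexive sheaves.

\begin{remark}
We prove only $C^{1,\delta}$ regularity for the deformed surfaces. We do not compute $\dim\mathbb K_0-\dim\mathbb K_1$ in general, and we do not claim that Theorem \ref{deform} produces every nearby singular instanton.
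\end{remark}

\subsection{Outline of the proofs and organization}
The idea of the proof comes from Takahashi's work on $\mathbb Z/2$-harmonic spinors \cite{Tak}. There, solutions of the linearized equation have a leading term along the singular curve which is too large, and he cancels it by displacing the curve. In our problem an admissible perturbation of $A$ has size $O(r^{\delta-1})$. A solution of $La=\mathfrak f$ instead has the form
\[
a=\iota_XF_A+O(r^{\delta-1}),
\]
where $X$ extends a normal vector field $\eta$ along $\Sigma$. The first term has size $r^{-2}$, and it is exactly the effect of displacing $\Sigma$ by $\eta$. We fix the notation in Section 2, study the flat model in Section 3, and prove this expansion and the Fredholm property in Section 4.

Takahashi extends his displacement by a sum over geometrically decreasing scales. We do the same with Whitney's extension operator, and no derivatives are lost. Related smoothing extensions are used by Parker \cite{Pa} and Sun \cite{Su}. As in Donaldson's work \cite{D1,D2}, the diffeomorphisms must also preserve a structure on the normal bundle. Theorem \ref{deform} then follows in Section 5 from the ordinary implicit function theorem.

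Section 6 proves Theorem \ref{CY}. In Section 7 we apply it to a Calabi--Yau orbifold of Joyce, divide by an antiholomorphic involution, and transplant the instanton to Joyce's resolution of the quotient.

\section{Basic setting}
In Sections 2--5, $\Omega$ and $A$ are as in Theorem \ref{deform}, and $F=F_A$. We allow $M$ to have isolated orbifold points away from $\Sigma$. Let $U$ be a tubular neighborhood of $\Sigma$ and $\nu$ the normal bundle. We fix $\delta>0$ smaller than the rate of $A$ and than the number $\delta_0$ of Lemma \ref{roots}.

\subsection{Function spaces}
The half-spinor bundles are $S^-=T^*M$ and $S^+=\R\oplus\Lambda^2_7$. The Dirac operator twisted by the adjoint bundle is $D=L\oplus L^*$. All sections below are twisted in this way.

\begin{definition}
The norm of $C^{k,\delta}_\lambda$ is the supremum over $x$ of $r(x)^{-\lambda}$ times the scale-invariant $C^{k,\delta}$ norm on the ball $B(x,cr(x))$. Here $c>0$ is small and fixed. We also set
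\[
\mathcal H=\{u\in r^{1/2}L^2\ |\ \nabla u\in r^{-1/2}L^2\}.
\]
\end{definition}

Cutting off at $r=\varepsilon$ shows that sections with compact support in $M\setminus\Sigma$ are dense in $\mathcal H$. Summing the interior estimates on the balls $B(x,cr(x))$ gives
\begin{equation}\label{int}
\|r^{1/2}\nabla u\|_{L^2}\le C\big(\|r^{1/2}Du\|_{L^2}+\|r^{-1/2}u\|_{L^2}\big).
\end{equation}
The same holds with a ball centered on $\Sigma$ on the left and the doubled ball on the right.

Translations in $y$ preserve $A_0$, and so do the linear maps $(y,z)\mapsto(ay+bz,gz)$ with $a,b$ real linear and $g\in U(3)$. Hence each $p\in\Sigma$ has a chart centered at $p$ in which $\Omega=\Omega_0$ at $p$. In this chart, on $B_\rho(p)$,
\begin{equation}\label{close}
|F-F_0|\le C\rho^\delta r^{-2},\qquad |(D-D_0)u|\le C\rho^\delta(|\nabla u|+r^{-1}|u|).
\end{equation}
Here $D_0$ is the operator of $(\Omega_0,A_0)$, and $C$ is independent of $p$.

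\subsection{Infinitesimal displacements of $\Sigma$}
For $p\in\Sigma$, let $\mathfrak s_p=\mathfrak{su}(\nu_p)\subset\Lambda^2_{21}$. Let $\mathfrak m_p$ be the orthogonal complement in $\mathfrak{spin}(7)$ of the stabilizer of $T_p\Sigma$. Neither depends on an orientation of $\Sigma$. By transitivity, each $w\in\Hom(T_p\Sigma,\nu_p)$ is the normal component of $\Xi_w|_{T_p\Sigma}$ for a unique $\Xi_w\in\mathfrak m_p$.

\begin{definition}
An endomorphism of $T_pM$ is \emph{adapted} if it lies in $\mathfrak m_p+\Hom(T_pM,T_p\Sigma)$.
\end{definition}

\begin{lemma}\label{basic}
{\bf a.} Let $T$ be a $C^{0,\delta}$ homomorphism defined on $\Lambda^2$ which vanishes on $\mathfrak s$ along $\Sigma$. Then $\|TF\|_{C^{0,\delta}_{\delta-2}}\le C\|T\|_{C^{0,\delta}}$.\\[1mm]
{\bf b.} For every vector field $X$,
\begin{equation}\label{lie}
L(\iota_XF)=\big(\langle dX^\flat,F\rangle,\ -2(\mathcal L_X\pi_7)F\big).
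\end{equation}
The right side is bilinear in $\nabla X$ and $F$. It vanishes when $\nabla X$ is adapted at $p$ and $F$ is replaced by an element of $\mathfrak s_p$.
\end{lemma}

\begin{proof}
Extend $\mathfrak s$ smoothly over $U$. By Definition \ref{def}, the component of $F$ orthogonal to $\mathfrak s$ lies in $C^{0,\delta}_{\delta-2}$. The restriction $T|_{\mathfrak s}$ vanishes on $\Sigma$, so it lies in $C^{0,\delta}_\delta$. This proves {\bf a}.

Since $\Omega$ is torsion-free, $d_A^*F=0$, which gives the first component of \eqref{lie}. For the second, take the covariant Lie derivative of $\pi_7F=0$ and use the Bianchi identity. Since $\pi_7$ is parallel, $\mathcal L_X\pi_7$ is, up to sign, the commutator of $\pi_7$ with the action of $\nabla X$. Elements of $\mathfrak m_p$ commute with $\pi_7$ and are orthogonal to $\mathfrak s_p$. Elements of $\Hom(T_pM,T_p\Sigma)$ act as zero on $\mathfrak s_p$ and are also orthogonal to it.
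\end{proof}

Consider pairs $\eta\in C^{1,\delta}(\Sigma;\nu)$, $\Xi\in C^{0,\delta}(\Sigma;\End TM)$ with $\Xi|_{T\Sigma}=\nabla\eta$. Whitney's extension operator \cite[Ch.~VI]{St}, followed by a cut-off, gives a $C^{1,\delta}$ vector field $X=\mathsf E(\eta,\Xi)$ supported in $U$. It has $X=\eta$ and $\nabla X=\Xi$ along $\Sigma$. The map $\mathsf E$ is linear and bounded. The field $X$ is smooth off $\Sigma$, with $|\nabla^kX|\le C_kr^{1+\delta-k}$ for $k\ge2$.

Given $\eta$, let $w=\nabla^\nu\eta$. Let $\Xi(\eta)$ be the endomorphism equal to $\nabla\eta$ on $T\Sigma$ and to $\Xi_w$ on $\nu$. It is adapted. Put $X_\eta=\mathsf E(\eta,\Xi(\eta))$. By Lemma \ref{basic}, we have a bounded operator
\begin{equation}\label{frakL}
\mathfrak L:C^{1,\delta}(\Sigma;\nu)\oplus C^{1,\delta}_{\delta-1}\to C^{0,\delta}_{\delta-2},\qquad \mathfrak L(\eta,a)=L(a-\iota_{X_\eta}F).
\end{equation}

\section{Harmonic sections on the Euclidean model}
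\subsection{Homogeneous solutions}
Let $\gamma_1,\gamma_2$ be Clifford multiplication by the real coordinate vectors of $\C$, and $\gamma_r$ Clifford multiplication by $\partial_r$. For $u=r^{-5/2}V$ we have
\begin{equation}\label{polar}
D_0u=r^{-5/2}\gamma_r\Big(\partial_rV-\frac1rPV+\sum_{i=1}^2K_i\partial_{y_i}V\Big),\qquad K_i=-\gamma_r\gamma_i .
\end{equation}
Here $P$ is the twisted Dirac operator of $S^5$. It is self-adjoint and elliptic, preserves $S^\pm$, commutes with $\gamma_i$, and anticommutes with $\gamma_r$. So the skew-adjoint operators $K_i$ anticommute with $P$. Solutions which are independent of $y$ and homogeneous of degree $\lambda$ correspond to the eigenvalue $\lambda+\frac52$ of $P$.

The following lemma is contained in Wang's computation \cite{W1}. We include a short proof.

\begin{lemma}\label{roots}
There is $\delta_0\in(0,\frac12]$ such that $\pm\frac12$ are the only eigenvalues $\mu$ of $P$ with $|\mu|\le\frac32+\delta_0$. The solutions of $L_0a=0$ which are independent of $y$ and homogeneous of degree $-2$ are the forms $\iota_vF_0$, $v\in\C^3$. These are non-zero for $v\neq0$.
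\end{lemma}

\begin{proof}
The spectrum is discrete. Using $\gamma_1$ and $\gamma_r$, it suffices to study 1-forms $a$ with $L_0a=0$, independent of $y$, and of degree $\lambda\in[-\frac52,-1]$.

{\bf Step 1}. The holonomy of $A_0$ on $S^5$ is $SO(3)$, so $\nabla^*\nabla$ is strictly positive on the adjoint bundle of $S^5$. A harmonic section of degree $\kappa$ on $\C^3\setminus0$ restricts to an eigensection with eigenvalue $\kappa(\kappa+4)$. Hence
\begin{equation}\label{noharm}
\text{there is no non-zero harmonic section of degree }\kappa\in[-4,0].
\end{equation}
We have $D_0^2=\nabla^*\nabla+\gamma(F_0)$, and $\mathfrak{su}(3)$ annihilates $dy_1$ and $dy_2$. So the $dy$-components of $a$ are harmonic, and they vanish by \eqref{noharm}. Since $\mathfrak{spin}(7)\cap\mathfrak{so}(6)=\mathfrak{su}(3)$, the equation becomes $\db\alpha=\db^*\alpha=0$ for $\alpha=a^{0,1}$ on $\C^3\setminus0$.

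{\bf Step 2}. Decompose under the circle action. We may then assume that multiplication by $\tau\in\C^*$ pulls $\alpha$ back to $\tau^k\bar\tau^l\alpha$, with $k+l=\lambda+1$ and $k-l\in\mathbb Z$. Let $u$ be the contraction of $\alpha$ with $\sum\bar z_i\partial/\partial\bar z_i$. Cartan's formula gives $\db u=l\alpha$. So $u$ is harmonic of degree $\lambda+1$, and $u=0$ by \eqref{noharm}.

If $\alpha\ne0$, it follows that $l=0$ and $k\in\{-1,0\}$. Thus $\alpha$ descends to a $\db$-closed form on $\PP^2$ with values in $\End T\PP^2(k)$. If this form were exact, its primitive would be harmonic of degree $k$, and its trace-free part would vanish by \eqref{noharm}. So the solutions inject into $H^1(\End T\PP^2(k))$. The Euler sequence gives
\[
0\to T^*\PP^2(k)\to T^*\PP^2(k+1)^{\oplus3}\to\End T\PP^2(k)\to0 .
\]
By Bott's formula, this $H^1$ is $0$ for $k=0$ and $\C^3$ for $k=-1$.

{\bf Step 3}. The forms $\iota_vF_0$ solve the equation by \eqref{lie}. The Fubini--Study curvature has no null vector on $\PP^2$, so $\iota_vF_0$ vanishes at $z$ only if $v\in\C z$. These forms therefore fill out the space of real dimension at most six found in Step 2.
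\end{proof}

\subsection{A weighted estimate}
\begin{lemma}\label{iso}
The operator $D_0:\mathcal H\to r^{-1/2}L^2$ on $\C\times\C^3$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $u$ have compact support in $\{z\neq0\}$, and use the measure $dr\,dy\,d\mathrm{vol}_{S^5}$. By \eqref{polar},
\[
\|r^{1/2}D_0u\|^2_{L^2}=\int r\,\Big|\partial_rV+\sum K_i\partial_{y_i}V\Big|^2+\frac{|PV|^2}{r}-2\Big\langle\partial_rV+\sum K_i\partial_{y_i}V,\,PV\Big\rangle .
\]
The operators $P$ and $PK_i$ are symmetric. So the last term, integrated over $S^5$, is a sum of total derivatives. Lemma \ref{roots} now gives $\|r^{1/2}D_0u\|_{L^2}\ge\frac12\|r^{-1/2}u\|_{L^2}$. By \eqref{int} and density, $D_0$ is injective with closed range. An element of $r^{1/2}L^2$ which annihilates the range solves $D_0u=0$. It lies in $\mathcal H$ by \eqref{int}, so it is zero.
\end{proof}

\subsection{Leading terms}
On the model and on $M$ we use the norms
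\[
\|u\|^2_{p,\rho}=\rho^{-7}\int_{B_\rho(p)}r^{-1}|u|^2 .
\]
If $|u|\le r^\lambda$ with $\lambda>-\frac52$, then $\|u\|_{p,\rho}\le C\rho^\lambda$. For $v\in\C^3$ and $w\in\Hom(\R^2,\C^3)$, put
\[
J^0_{v,w}=\iota_{v+\Xi_wx}F_0=\iota_{v+w(y)}F_0+\iota_{\Xi_wz}F_0 .
\]
It solves $L_0J^0_{v,w}=0$ by Lemma \ref{basic}. By Lemma \ref{roots} and scaling, $\|J^0_{v,w}\|_{0,\rho}$ is comparable to $\rho^{-2}|v|+\rho^{-1}|w|$.

\begin{lemma}\label{decay}
Suppose that $L_0a=0$ on $B_1\setminus\{z=0\}$ and $\|a\|_{0,1}\le1$. Then there are $v,w$ with $|v|+|w|\le C$ and $\|a-J^0_{v,w}\|_{0,\theta}\le C\theta^{\delta_0-1}$ for $\theta\le\frac14$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function supported in $B_1$. By \eqref{int}, $\chi a\in\mathcal H$, and $L_0(\chi a)=\gamma(d\chi)a$ has its $y$-derivatives in $r^{-1/2}L^2$. Lemma \ref{iso}, applied to difference quotients, bounds $\partial_ya$ in $r^{1/2}L^2$ on a smaller ball. By induction, all $y$-derivatives are bounded in this way.

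Let $\mathcal V=L^2((0,\frac14)\times S^5,dr/r)$. Then $V=r^{5/2}a$ is a smooth function of $y$ with values in $\mathcal V$, with bounds for $|y|\le\frac14$. It satisfies
\[
(r\partial_r-P)V=-r\sum K_i\partial_{y_i}V .
\]
We use the following fact, which is proved by integrating in each eigenspace of $P$ and applying Hardy's inequality. Suppose $V\in r^s\mathcal V$ and $(r\partial_r-P)V\in r^{s'}\mathcal V$, where $s<s'$ and $s'$ is not an eigenvalue. Then $V$ is, with bounds, the sum of an element of $r^{s'}\mathcal V$ and terms $r^\mu c_\mu$, where $s<\mu<s'$ and $Pc_\mu=\mu c_\mu$.

With $(s,s')=(0,1)$ we get $V=r^{1/2}c(y)+V_1$. Here $c$ and $V_1\in r\mathcal V$ are smooth in $y$. Define $c_1$ by $(\frac32-P)c_1=-\sum K_i\partial_{y_i}c$. Then $V_2=V_1-r^{3/2}c_1$ satisfies $(r\partial_r-P)V_2\in r^2\mathcal V$. With $(s,s')=(1,\frac32+\delta_0)$ we get $V_2\in r^{3/2+\delta_0}\mathcal V$.

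By Lemma \ref{roots}, the linear Taylor polynomial of $c$ corresponds to $\iota_{v+w(y)}F_0$ for unique $v,w$. The coefficient of $r^{3/2}$ in $r^{5/2}J^0_{v,w}$ solves the same equation as $c_1(0)$, so it equals $c_1(0)$. Hence
\[
r^{5/2}(a-J^0_{v,w})=O(r^{1/2}|y|^2+r^{3/2}|y|)+V_2 ,
\]
and integration over $B_\theta$ finishes the proof.
\end{proof}

\section{The Fredholm property}
\subsection{The operator with $\Sigma$ fixed}
\begin{pro}\label{fred}
The operator $L:\mathcal H\to r^{-1/2}L^2$ is Fredholm. Its kernel is $\mathbb K_0$, and its range is the annihilator of $\mathbb K_1$.
\end{pro}

\begin{proof}
By Lemma \ref{iso} and \eqref{close}, $\|u\|_{\mathcal H}\le C\|r^{1/2}Du\|_{L^2}$ for $u$ supported in a small ball centered on $\Sigma$. Patch these estimates with a fixed partition of unity. If $u$ is supported in $\{r<\varepsilon\}$, the commutator terms are at most $C\|r^{1/2}u\|_{L^2}\le C\varepsilon\|u\|_{\mathcal H}$, and can be absorbed. For general $u$ we therefore have
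\[
\|u\|_{\mathcal H}\le C\big(\|r^{1/2}Du\|_{L^2}+\|u\|_{L^2(r\ge\varepsilon/4)}\big).
\]
By Rellich's lemma, $L$ and $L^*$ have finite dimensional kernel and closed range. By \eqref{int}, solutions in $r^{1/2}L^2$ lie in $\mathcal H$. Duality and density identify the annihilator of the range of $L$ with $\mathbb K_1$.
\end{proof}

\subsection{The leading term is a displacement}
\begin{pro}\label{expand}
Let $a\in\mathcal H$ and $La=\mathfrak f\in C^{0,\delta}_{\delta-2}$. Then $a=b+\iota_{X_\eta}F$ for unique $\eta\in C^{1,\delta}(\Sigma;\nu)$ and $b\in C^{1,\delta}_{\delta-1}$. Their norms are at most $CN$, where $N=\|\mathfrak f\|_{C^{0,\delta}_{\delta-2}}+\|r^{-1/2}a\|_{L^2}$.
\end{pro}

\begin{proof}
We use a decay iteration of the kind used by Simon \cite{Si}. For $p\in\Sigma$, $v\in\nu_p$ and $w\in\Hom(T_p\Sigma,\nu_p)$, let $X_{p,v,w}$ be the field $v+\Xi_wx$ in normal coordinates at $p$. Put $J_{p,v,w}=\iota_{X_{p,v,w}}F$. By \eqref{close} and Lemma \ref{basic} {\bf b}, on $B_\rho(p)$,
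\begin{equation}\label{J}
\begin{aligned}
|J_{p,v,w}-J^0_{v,w}|&\le C\rho^\delta(|v|+\rho|w|)r^{-2},\\
|LJ_{p,v,w}|&\le C\rho^\delta(|v|+|w|)r^{-2}.
\end{aligned}
\end{equation}
In particular, for small $\rho$,
\begin{equation}\label{two}
C^{-1}\|J_{p,v,w}\|_{p,\rho}\le\rho^{-2}|v|+\rho^{-1}|w|\le C\|J_{p,v,w}\|_{p,\rho}.
\end{equation}

{\bf Step 1}. We claim that there are $\theta,\rho_0>0$ with the following property. Let $\rho\le\rho_0$, $u\in\mathcal H$ on $B_\rho(p)$, and $Q=\|u\|_{p,\rho}+\|rLu\|_{p,\rho}$. Then there are $v,w$ with $\rho^{-2}|v|+\rho^{-1}|w|\le CQ$ and
\begin{equation}\label{one}
\|u-J_{p,v,w}\|_{p,\theta\rho}\le\tfrac12\theta^{\delta-1}\|u\|_{p,\rho}+C\|rLu\|_{p,\rho}.
\end{equation}
To see this, use Lemma \ref{iso} to solve $L_0u_1=1_{B_{\rho/2}}L_0u$. By \eqref{int} and \eqref{close}, $\|u_1\|_{p,\rho}\le C(\|rLu\|_{p,\rho}+\rho^\delta Q)$. Apply Lemma \ref{decay}, rescaled, to $u-u_1$ on $B_{\rho/2}$. With \eqref{J}, this bounds the left side of \eqref{one} by
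\[
C\theta^{\delta_0-1}Q+C_\theta(\rho^\delta Q+\|rLu\|_{p,\rho}).
\]
Since $\delta<\delta_0$, we obtain \eqref{one} by choosing first $\theta$ and then $\rho_0$.

{\bf Step 2}. Let $\rho_k=\theta^k\rho_0$ and $(v_0,w_0)=0$. Apply Step 1 to $u_k=a-J_{p,v_k,w_k}$ on $B_{\rho_k}(p)$, and add the resulting pair to $(v_k,w_k)$ to define $(v_{k+1},w_{k+1})$. Put
\[
e_k=\rho_k^{1-\delta}\|u_k\|_{p,\rho_k},\qquad m_k=N+|v_k|+|w_k| .
\]
By \eqref{J}, $\|rLu_k\|_{p,\rho_k}\le Cm_k\rho_k^{\delta-1}$. Hence
\[
e_{k+1}\le\tfrac12e_k+C_1m_k,\qquad \rho_k^{-1}|v_{k+1}-v_k|+|w_{k+1}-w_k|\le C\rho_k^\delta(e_k+m_k).
\]
So $\max(e_k,2C_1m_k)$ grows by a factor at most $1+C\rho_k^\delta$ at each step, and it remains below $CN$. Therefore $(v_k,w_k)$ converges to a pair $(v_p,w_p)$ of norm at most $CN$. By \eqref{two},
\begin{equation}\label{camp}
\|a-J_{p,v_p,w_p}\|_{p,\rho}\le CN\rho^{\delta-1}\qquad(\rho\le\rho_0).
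\end{equation}

{\bf Step 3}. Let $q\in\Sigma$, and let $X$ be a vector field on $B_\rho(q)$ with $C^{1,\delta}$ norm at most $CN$. Suppose that the tangential part of $X(q)$, and the distance from $\nabla X(q)$ to the adapted endomorphisms, are at most $CN\rho$. Let $v,w$ be the normal components of $X(q)$ and $\nabla X(q)|_{T_q\Sigma}$. Then
\begin{equation}\label{comp}
\|\iota_XF-J_{q,v,w}\|_{q,\rho}\le CN\rho^{\delta-1}.
\end{equation}
Indeed, up to $O(N\rho^{1+\delta})$, the field $X-X_{q,v,w}$ takes values in $T_q\Sigma$ and has size $O(N\rho)$. Such a field annihilates $F_0$, so \eqref{close} gives \eqref{comp}.

Set $\eta(p)=v_p$. Apply \eqref{comp} to $X=X_{p,v_p,w_p}$ with $\rho=\mathrm{dist}(p,q)$. Combining this with \eqref{camp} at $p$ and at $q$, and with \eqref{two}, we get
\[
|\eta(q)-X_{p,v_p,w_p}(q)^\nu|\le CN\,\mathrm{dist}(p,q)^{1+\delta}.
\]
Thus $\eta$ has a first order Taylor expansion at every point, with a uniform remainder. It follows that $\|\eta\|_{C^{1,\delta}}\le CN$ and $\nabla^\nu\eta(p)=w_p$.

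{\bf Step 4}. Let $b=a-\iota_{X_\eta}F$. By \eqref{camp}, and by \eqref{comp} for $X_\eta$, we have $\|b\|_{p,\rho}\le CN\rho^{\delta-1}$ for all $p$ and small $\rho$. Also $\|Lb\|_{C^{0,\delta}_{\delta-2}}\le CN$ by Lemma \ref{basic}. Schauder estimates on the balls $B(x,cr(x))$ give $\|b\|_{C^{1,\delta}_{\delta-1}}\le CN$. Finally, if $\iota_{X_\eta}F=O(r^{\delta-1})$, then \eqref{comp} and \eqref{two} force $\eta=0$. This proves uniqueness.
\end{proof}

\begin{theorem}\label{Fred}
The operator $\mathfrak L$ in \eqref{frakL} is Fredholm, with kernel isomorphic to $\mathbb K_0$ and cokernel isomorphic to $\mathbb K_1$.
\end{theorem}

\begin{proof}
The map $(\eta,a)\mapsto a-\iota_{X_\eta}F$ takes values in $\mathcal H$. By Proposition \ref{expand} it is a bijection onto $\{u\in\mathcal H\,|\,Lu\in C^{0,\delta}_{\delta-2}\}$. The space $C^{0,\delta}_{\delta-2}$ is dense in $r^{-1/2}L^2$. So the theorem follows from Proposition \ref{fred}.
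\end{proof}

\section{Perturbation of $\Sigma$ and the proof of Theorem \ref{deform}}
\subsection{The diffeomorphisms}
\begin{lemma}\label{diffeo}
For $\Omega'$ near $\Omega$ in $C^4(U)$ and small $\eta\in C^{1,\delta}(\Sigma;\nu)$, there is a $C^{1,\delta}$ diffeomorphism $\phi=\phi_{\Omega',\eta}$, supported in $U$, with the following properties.\\[1mm]
{\bf a.} $\phi|_\Sigma=\exp\eta$, and $d\phi$ induces a unitary map from $TM/T\Sigma$, with the structure defined by $\Omega$, to $TM/T\phi(\Sigma)$, with the structure defined by $\Omega'$.\\[1mm]
{\bf b.} $\phi$ is smooth off $\Sigma$, with $|\nabla^k\phi|\le C_kr^{1+\delta-k}$ for $k\ge2$.\\[1mm]
{\bf c.} $\phi$ is a $C^2$ function of $(\Omega',\eta)$. At $(\Omega,0)$ it is the identity, and its derivative in the direction $\eta$ is $X_\eta$.
\end{lemma}

\begin{proof}
We take $\phi=\exp\mathsf E(\eta,\Xi(\eta)+n)$. Here $n$ is a section of the orthogonal complement of $\mathfrak u(\nu)$ in $\End\nu$, extended by zero on $T\Sigma$. At $p\in\Sigma$, condition {\bf a} is an equation with values in $GL(\nu_p)/U(\nu_p)$. It depends smoothly on $n(p)$, on the 1-jet of $\eta$ at $p$, and on $\Omega'(\exp_p\eta(p))$. At the base point, its derivative in $n(p)$ is an isomorphism. So the finite dimensional implicit function theorem expresses $n(p)$ as a smooth function of the other data.

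Suppose $\Omega'=\Omega$. To first order in $\eta$, and in a parallel frame, $d\phi_p=1+\Xi(\eta)+n$. Elements of $\mathfrak m_p$ preserve $\Omega$, and elements of $\Hom(T_pM,T_p\Sigma)$ act trivially on $T_pM/T_p\Sigma$. Hence $n$ vanishes to second order in $\eta$. The remaining statements follow from the properties of $\mathsf E$, and from the fact that composition with a $C^4$ function is a $C^2$ operation on $C^{0,\delta}$.
\end{proof}

\subsection{The nonlinear equation}
Let $\pi_7'$ be the projection defined by $\Omega'$. With $\phi=\phi_{\Omega',\eta}$, we set
\begin{equation}\label{NL}
\mathcal F(\Omega',\eta,a)=\Big(d_A^*(a-\iota_{X_\eta}F),\ 2\pi_7(\phi^*\pi_7')F_{A+a}\Big).
\end{equation}

\begin{pro}\label{nonlinear}
Near $(\Omega,0,0)$, $\mathcal F$ is a $C^2$ map between the spaces in \eqref{frakL}. Its derivative in $(\eta,a)$ at this point is $\mathfrak L$. If $\Omega'$ is smooth and $\mathcal F(\Omega',\eta,a)=0$, then $\phi_*(A+a)$ is an $\Omega'$-instanton with Fubini--Study singularities along $\phi(\Sigma)$.
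\end{pro}

\begin{proof}
The endomorphism $\phi^*\pi_7'\in C^{0,\delta}$ is a $C^2$ function of $(\Omega',\eta)$. By Lemma \ref{diffeo} {\bf a}, it vanishes on $\mathfrak s$ along $\Sigma$. So $(\phi^*\pi_7')F\in C^{0,\delta}_{\delta-2}$ by Lemma \ref{basic} {\bf a}. The terms $d_Aa$ and $[a\wedge a]$ lie in the same space, which is a module over $C^{0,\delta}$. This proves the first statement. The derivative of $(\phi^*\pi_7)F$ in $\eta$ is $(\mathcal L_{X_\eta}\pi_7)F$, so \eqref{lie} gives the second.

The projection $\pi_7$ is injective on the range of $\phi^*\pi_7'$. So at a zero of $\mathcal F$ we have $(\phi^*\pi'_7)F_{A+a}=0$. The equation $\mathcal F=0$ is a semilinear elliptic system for $a$. Its coefficients have scale-invariant bounds of all orders. The $k$-th derivatives of its inhomogeneous terms are $O(r^{\delta-2-k})$, by Lemma \ref{diffeo} {\bf b}. Interior estimates give $|\nabla^ka|\le C_kr^{\delta-1-k}$. Hence the charts $\phi\circ h$ satisfy Definition \ref{def}.
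\end{proof}

\begin{proof}[Proof of Theorem \ref{deform}]
Use Theorem \ref{Fred} to choose complements to the kernel and to the range of $\mathfrak L$. The implicit function theorem solves the component of $\mathcal F=0$ in the range, with $(\Omega',k)\in\mathcal U\times\mathbb B$ as parameters. Let $\mathrm{ob}$ be the remaining component, and apply Proposition \ref{nonlinear}.
\end{proof}

\section{Proof of the main theorem: Calabi--Yau orbifolds}
In this section we prove Theorem \ref{CY}. Let $r$ be the distance to $\Gamma$, and let $Y^\circ$ be the complement of $\Gamma$ and the orbifold points. The Laplacian $\Delta$ is non-negative. Since $E$ has rank two, stability means the following: every holomorphic line orbibundle $\mathcal L$ with a non-zero map $g:\mathcal L\to W^*$ such that $g(f)=0$ has $\deg\mathcal L<-\frac12\deg W$.

\subsection{Existence of the metric}
We use Mochizuki's extension \cite{Mo} of a theorem of Simpson \cite{Sim}.

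\begin{theorem}\label{Moch}
Let $X$ be a connected K\"ahler manifold with an integrable function $\varphi\geq0$. Suppose that every bounded $u\ge0$ with $\Delta u\le B\varphi$ satisfies $\sup u\le C_1B+C_2\int u\varphi$, and is harmonic if $B=0$. Let $(E,H_0)$ be a Hermitian holomorphic bundle with $|\Lambda_\omega F_{H_0}|\le C\varphi$. Suppose that every proper saturated subsheaf has smaller slope than $E$, where degrees are computed by integrating the curvature of the induced metrics. Then there is a metric $H=H_0e^s$, with $s$ bounded and trace-free, such that $\Lambda_\omega F_H$ is scalar.
\end{theorem}

Take $X=Y^\circ$ and $\varphi=1/r$. For bounded $u$, the inequality $\Delta u\le B\varphi$ extends to $Y$ in the sense of distributions. The Green's function of $Y$ has bounded integral against $\varphi$. So the first hypothesis holds.

Choose a Hermitian metric on $W$ for which $df:TY/T\Gamma\to W|_\Gamma$ is unitary. Let $H_0$ be $|f|$ times the quotient metric on $E$. It induces a smooth metric on $\det E=\det W$.

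Near a point of $\Gamma$, choose a smooth unitary frame of $W$. Use the components of $f$ as the coordinates $z$ of a smooth chart. Then $E$ is the bundle $z^\perp\subset\C^3$, and the Chern connection of the quotient metric is the projection of a smooth connection on $\C^3$. The projection of the trivial connection induces $A_0$. So the $SO(3)$-connection of $H_0$ is $A_0+a_0$, with $|\nabla^ka_0|\le C_kr^{-k}$. Since $\Lambda_\omega$ vanishes on $\mathfrak s$ along $\Gamma$, we get $|\Lambda_\omega F_{H_0}|\le C/r$.

We check the slope condition for $E^*\subset W^*$. By Levi's extension theorem, a saturated subsheaf of rank one on $Y^\circ$ is the image of a map $g:\mathcal L\to W^*$ as above, with zeros in codimension at least two. Its metric is $|g|^2|f|^{-1}$ times a smooth metric on $\mathcal L$. The Laplacians of $\log|g|$ and $\log|f|$ have no mass on the zero sets. So its degree is $\deg\mathcal L$, while that of $E^*$ is $-\deg W$. Theorem \ref{Moch} therefore gives a metric $H=H_0e^s$.

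The metric $H$ is smooth at the orbifold points. Indeed, on a uniformizing ball, Donaldson's solution of the Dirichlet problem \cite{D3} gives a smooth solution $H'$ with the same boundary values and determinant. The function $\tr(H^{-1}H')-2\ge0$ is bounded, is subharmonic off the center, and vanishes on the boundary. Hence $H=H'$.

\subsection{Behavior along the curve}
On the small spheres $\{y\}\times S^5$ of radius $r$, the irreducibility of $A_0$ gives
\begin{equation}\label{poinc}
\int|u|^2\le Cr^2\int|\nabla u|^2
\end{equation}
for trace-free endomorphisms $u$. As in \cite{JSW}, this is the source of the decay.

Let $\psi=\tr e^s-2$, which is comparable to $|s|^2$. By \cite[Lemma 3.1]{Sim} and the bound on $s$,
\[
\Delta\psi\le-c|\nabla s|^2+C/r .
\]
This holds across $\Gamma$ because $\psi$ is bounded. Fix $p\in\Gamma$ and let $m(\rho)=\sup_{B_\rho(p)}\psi$. Solve $\Delta\psi_1=C/r$ on $B_\rho(p)$ with zero boundary values; then $0\le\psi_1\le C\rho$. The function $m(\rho)-\psi+\psi_1$ is non-negative, and its Laplacian is at least $c|\nabla s|^2$. The weak Harnack inequality and the lower bound for the Green's function give, on $B_{\rho/4}(p)$,
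\[
m(\rho)-\psi+C\rho\ \ge\ c\rho^{-8}\int_{B_{\rho/4}}(m(\rho)-\psi)+c\rho^{-6}\int_{B_{\rho/2}}|\nabla s|^2 .
\]
By \eqref{poinc}, the last term is at least $c\rho^{-8}\int_{B_{\rho/4}}\psi$. So the right side is at least $c'm(\rho)$, and
\[
m(\rho/4)\le(1-c')m(\rho)+C\rho .
\]
Iterating, we find $\delta_1>0$ such that $|s|\le Cr^{2\delta_1}$.

Rescale $B(x,cr(x))$ to unit size. The K\"ahler metric and $H_0$ then have bounded geometry, after multiplying $H_0$ by a constant. The interior estimate of Bando and Siu \cite[Proposition 1]{BS}, see also \cite{JW}, bounds all derivatives of $s$ on this ball. By interpolation, $|\nabla^ks|\le C_kr^{\delta_1-k}$. After the gauge transformation $e^{s/2}$, the $SO(3)$-connection $A$ of $H$ satisfies Definition \ref{def} with smooth charts. This proves Theorem \ref{CY} {\bf a}.

\begin{remark}\label{unique}
The metric $H$ is determined by $H_0$. If $H'$ is a second solution, then $\tr(H^{-1}H')$ is bounded and subharmonic, hence constant. Then $H^{-1}H'$ is parallel. Inequality \eqref{poinc} also holds for $A$, so $H^{-1}H'$ is scalar, and the determinant condition gives $H=H'$.
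\end{remark}

\subsection{Vanishing of the obstruction}
We prove Theorem \ref{CY} {\bf b}.

{\bf Step 1}. We have $S^+\otimes\C=\Lambda^{0,\mathrm{even}}$ and $D=\sqrt2(\db+\db^*)$. An element of $\mathbb K_1$ thus gives trace-free $\End E$-valued forms $\beta_0,\beta,\beta_4\in r^{1/2}L^2$, of degrees $0,2,4$, with
\[
\db\beta_0+\db^*\beta=0,\qquad\db\beta+\db^*\beta_4=0 .
\]
Then $\nabla^*\nabla\beta_0=0$. So $|\beta_0|$ is subharmonic off $\Gamma$, and it remains so across $\Gamma$, since it is in $L^2$ and $\Gamma$ has real codimension six. Therefore $\beta_0$ is parallel, and $\beta_0=0$ by \eqref{poinc}. In the same way $\beta_4=0$. We are left with $\db\beta=\db^*\beta=0$.

{\bf Step 2}. For an orbibundle on $Y$ with a smooth metric, let $\mathsf G$ be $\db^*$ composed with the Green's operator. Its kernel is $O(\mathrm{dist}^{-7})$. For $1<\kappa<6$,
\[
\int_Y\mathrm{dist}(x,x')^{-7}r(x')^{-\kappa}\,dx'\le Cr(x)^{1-\kappa}.
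\]
The Schur test, with the test function $r^{-3}$, then shows that
\begin{equation}\label{schur}
\mathsf G:r^\kappa L^2\to r^{\kappa+1}L^2\quad\text{is bounded for }-3<\kappa<2 .
\end{equation}
Also $r^{-5/2}L^2\subset L^1$. So, by cutting off at $r=\varepsilon$, a form in $r^{-3/2}L^2$ which is $\db$-closed off $\Gamma$ is closed as a current on $Y$. If the relevant cohomology group vanishes, $\mathsf G$ gives a primitive, which is smooth off $\Gamma$. By hypothesis and Serre duality,
\[
H^3(W^*)=H^2(\End W)=H^2(\OO)=H^1(W)=0 .
\]

{\bf Step 3}. Let $\pi:W\to E$ be the projection and $f^\dagger=\langle\cdot,f\rangle/|f|^2$, so that $|\db f^\dagger|\le Cr^{-2}$. Let $\tilde\beta$ be the $\End W$-valued form with $\pi\tilde\beta=\beta\pi$ and $f^\dagger\tilde\beta=0$. Since $s$ is bounded, $\tilde\beta\in r^{1/2}L^2$. We have $\tilde\beta f=0$ and
\[
\db\tilde\beta=f\xi,\qquad\xi=-\db f^\dagger\wedge\tilde\beta\in r^{-3/2}L^2,\qquad\xi f=0,\qquad\db\xi=0 .
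\]
Using Step 2, we solve the following equations in turn. Each right side is closed by the preceding equations.
\begin{align*}
\db\gamma&=\xi, & \gamma&\in r^{-1/2}L^2\text{, with values in }W^*;\\
\db m&=\tilde\beta-f\gamma, & m&\in r^{3/2}L^2\text{, with values in }\End W;\\
\db l&=\gamma f, & l&\in r^{3/2}L^2\text{, scalar valued};\\
\db n&=(m+l)f, & n&\in r^{5/2}L^2\text{, with values in }W.
\end{align*}
The $(0,1)$-form $m'=m+l-\db(nf^\dagger)$ lies in $r^{1/2}L^2$ and satisfies $m'f=0$. So $\pi m'=u\pi$ for an $\End E$-valued form $u\in r^{1/2}L^2$, and
\[
\db u=\beta+(\db l)\,\mathrm{id}_E .
\]
Let $\chi_\varepsilon$ vanish for $r<\varepsilon$ and equal $1$ for $r>2\varepsilon$. Since $\beta$ is trace-free and $\db^*\beta=0$,
\[
\int\chi_\varepsilon|\beta|^2=\int\chi_\varepsilon\langle\db u,\beta\rangle\le C\int_{\varepsilon<r<2\varepsilon}r^{-1}|u||\beta|\longrightarrow0 .
\]
Hence $\beta=0$, and Theorem \ref{CY} is proved.

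\section{Proof of the main theorem: full holonomy}
\subsection{The sheaf}
We use Joyce's example \cite[\S15.3]{Jo}:
\begin{gather*}
Y=\{x_0^{12}+x_1^{12}+x_2^{12}+x_3^{12}+x_4^3+x_5^3=0\}\subset\PP(1,1,1,1,4,4),\\
\sigma(x_0,\dots,x_5)=(\bar x_1,-\bar x_0,\bar x_3,-\bar x_2,\bar x_5,\bar x_4).
\end{gather*}
This Calabi--Yau orbifold has three singular points $p_j$, given by $x_0=\dots=x_3=0$. They are the only fixed points of the antiholomorphic involution $\sigma$. There is a Calabi--Yau metric whose $\Spin(7)$-structure is $\sigma$-invariant. It descends to a structure $\Omega_Z$ on $Z=Y/\sigma$. The singular points of $Z$ are modelled on $\R^8/G$, where $G$ has order $8$.

Let $R=\bigoplus R_k$ be the coordinate ring of $Y$. It is a hypersurface ring of dimension five with an isolated singularity. So $H^q(\OO(k))=0$ for $0<q<4$ and all $k$. By Grothendieck's theorem \cite[Exp.~XI]{SGA}, $R$ is factorial, so every line orbibundle is some $\OO(k)$.

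For $g\in R_k$ put $g^\sigma=\overline{g\circ\sigma}$; then $g^{\sigma\sigma}=(-1)^kg$. Take
\[
W=\OO(d)\oplus\OO(d)\oplus\OO(e),\qquad f=(f_1,f_2,f_3),\qquad f_2=f_1^\sigma,\quad f_3=f_3^\sigma .
\]
The sections of this form are the fixed points of the antilinear involution $(f_1,f_2,f_3)\mapsto(-f_2^\sigma,f_1^\sigma,f_3^\sigma)$. So they are Zariski dense in $H^0(W)$. The bundle $W$ is globally generated away from the $p_j$, and $\OO(e)$ is globally generated everywhere. By Bertini's theorem we can choose $f$ so that $f_3(p_j)\ne0$ and $f$ vanishes transversally along a curve $\Gamma$.

The curve $\Gamma$ is a complete intersection, hence connected. It has $\deg\OO(1)|_\Gamma=\frac34d^2e$ and $K_\Gamma=\OO(2d+e)$. The involution $\sigma$ acts on it freely and reverses its orientation. So $\Sigma=\Gamma/\sigma$ is connected and non-orientable, with the Euler characteristic stated in Theorem \ref{main}.

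\begin{lemma}\label{example}
On $Z$ there is an $\Omega_Z$-instanton $A$ with regular Fubini--Study singularities along $\Sigma$ and with $\mathbb K_1=0$. At each $p_j$, the group $G$ acts trivially on the fiber of its adjoint bundle.
\end{lemma}

\begin{proof}
A non-zero map $g:\OO(-k)\to W^*$ with $g(f)=0$ is a relation $\sum g_if_i=0$ of degree $k$. Since $(f_1,f_2,f_3)$ is a regular sequence, all relations are generated by the Koszul relations. Hence
\[
k\ge\min(2d,d+e)>\tfrac12(2d+e),
\]
and $E$ is stable. The cohomological hypotheses of Theorem \ref{CY} {\bf b} hold because $W$ is a sum of line bundles.

The map $(w_1,w_2,w_3)\mapsto(\bar w_2,-\bar w_1,\bar w_3)$ lifts $\sigma$ to an antilinear map of $W$ preserving $f$. Its square is the action of $-1\in\C^*$, because $d$ is odd and $e$ is even. So it is an involution of the orbibundle $W$. Choose the metric on $W$ to be invariant. By Remark \ref{unique}, $H$ is invariant, so the connection on $\mathfrak{su}(E)$ descends to $Z$. Its space $\mathbb K_1$ injects into that of $Y$, and therefore vanishes.

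At $p_j$ we have $f_1=f_2=0$, because $d$ is odd. So the fiber of $E$ is the $(w_1,w_2)$-plane. The isotropy group $\mathbb Z/4$ of $Y$ acts on it by scalars. The other elements of $G$ act by $(w_1,w_2)\mapsto\tau(\bar w_2,-\bar w_1)$ with $|\tau|=1$. All these maps commute with $\mathfrak{su}(2)$.
\end{proof}

\subsection{Joyce's resolution}
Joyce constructs $M$ by replacing a neighborhood of each $p_j$ in $Z$ with a torsion-free ALE $\Spin(7)$-manifold $(X_j,\Omega_j)$, scaled by a small factor $t$. Let $\varrho$ be a weight function on $M$ which is the radius on the necks, is comparable to $t$ on the cores of the $X_j$, and is comparable to $1$ elsewhere. We say that a family of tensors is $o(1)$ if, for each $k$, its scale-invariant $C^k$ norms on the balls $B(x,c\varrho(x))$ tend to zero uniformly as $t\to0$. We use the following results from \cite[\S\S13.6--13.7, 15.2--15.3]{Jo}.
\begin{itemize}
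\item There are $\Spin(7)$-structures $\Omega^t$ on $M$ which equal $\Omega_Z$ outside shrinking neighborhoods of the $p_j$. They satisfy $\Omega^t-\Omega_Z=o(1)$ on $\{\varrho\ge t^{3/4}\}$ and $\Omega^t-t^4\Omega_j=o(1)$ on $\{\varrho\le t^{1/4}\}$.
\item For small $t$ there is a smooth anti-self-dual 4-form $\zeta_t$, with $\|\zeta_t\|_{C^0}\to0$, such that $\tilde\Omega^t=\Theta(\Omega^t+\zeta_t)$ is torsion-free. Here $\Theta$ is the pointwise projection onto $\Spin(7)$-structures.
\item For a suitable choice of the $X_j$, the manifold $M$ is simply connected and $\tilde\Omega^t$ has holonomy $\Spin(7)$.
\end{itemize}

On a rescaled ball, $d\Theta(\Omega^t+\zeta_t)=0$ is a quasilinear first order system for $\zeta_t$. Its symbol is $C^0$-close to that of $d$ on anti-self-dual forms, which is injective. Moreover $d\Omega^t=o(1)$. Interior $L^p$ estimates, followed by Schauder estimates, give
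\begin{equation}\label{o1}
\tilde\Omega^t-\Omega^t=o(1).
\end{equation}

By Lemma \ref{example}, radial parallel transport trivializes the bundle of $A$ near each $p_j$. In this gauge $|\nabla^kA|\le C_k\varrho^{1-k}$. Cut off the connection form between $\varrho=t^{1/2}$ and $\varrho=2t^{1/2}$, and extend by the trivial connection. This gives a connection $A^t$ on $M\setminus\Sigma$ which equals $A$ on $U$.

\subsection{Solving the equation}
We use the spaces \eqref{frakL} near $\Sigma$. Away from $\Sigma$ we use the scale-invariant spaces $C^{1,\delta}_{-1}$ and $C^{0,\delta}_{-2}$ defined with the weight $\varrho$. We use the same spaces on $Z$ and on $X_j$, with $\varrho$ the radius. Let $\mathfrak L_t$ and $\mathcal F_t$ be defined by \eqref{frakL} and \eqref{NL} for $(\Omega^t,A^t)$.

\begin{lemma}\label{right}
For small $t$, the operator $\mathfrak L_t$ has a right inverse $\mathsf R_t$ which is bounded independently of $t$.
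\end{lemma}

\begin{proof}
{\bf Step 1}. The operator $\mathfrak L$ on $Z$ has a bounded right inverse $\mathsf R_Z$ in these spaces. Indeed, the right-hand side lies in $r^{-1/2}L^2$ and $\mathbb K_1=0$, so Proposition \ref{fred} gives a solution in $\mathcal H$. Near $\Sigma$, the proof of Proposition \ref{expand} gives the required decomposition and bounds. Near $p_j$, a local parametrix with kernel $O(\mathrm{dist}^{-7})$ gives the bound $C\varrho^{-1}$, and Schauder estimates give the rest.

On $X_j$, with the trivial connection, $L:C^{1,\delta}_{-1}\to C^{0,\delta}_{-2}$ is a Dirac operator. It is Fredholm, because the Euclidean Dirac operator in dimension eight has no indicial root in $(-7,0)$; see \cite{LM}. Its kernel and cokernel consist of decaying harmonic spinors. These vanish by the Lichnerowicz formula and the maximum principle. Let $\mathsf R_X$ be the inverse on the union of the rescaled $X_j$. Its norm is independent of $t$.

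{\bf Step 2}. Let $\vartheta$ be a cut-off function equal to $0$ for $\varrho\le t^{1/2}$ and to $1$ for $\varrho\ge2t^{1/2}$. Let $\chi_1$ equal $1$ on $\{\varrho\ge t^{1/2}\}$ and be supported in $\{\varrho\ge t^{3/4}\}$. Let $\chi_2$ equal $1$ on $\{\varrho\le2t^{1/2}\}$ and be supported in $\{\varrho\le t^{1/4}\}$. Taking functions of $\log\varrho$, we can arrange $\varrho^k|\nabla^k\chi_i|\le C_k/|\log t|$ for $k\geq1$. Put
\[
\mathsf R'\mathfrak f=\chi_1\mathsf R_Z(\vartheta\mathfrak f)+\chi_2\mathsf R_X((1-\vartheta)\mathfrak f).
\]
Here $\chi_1$ does not change the component $\eta$, and the nearby bundles $\Lambda^2_7$ are identified by orthogonal projection. On the support of each $\chi_i$, the operator $\mathfrak L_t$ differs from the corresponding model by an operator whose norm tends to zero. The commutators with $\chi_i$ have norm $O(1/|\log t|)$. Hence $\|\mathfrak L_t\mathsf R'-1\|\to0$, and we take $\mathsf R_t=\mathsf R'(\mathfrak L_t\mathsf R')^{-1}$.
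\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On $U$, the data $(\Omega^t,A^t)$ are the fixed data $(\Omega_Z,A)$. Outside $U$ we have $\phi=\mathrm{id}$ and $X_\eta=0$. So Proposition \ref{nonlinear} applies to $\mathcal F_t$, except that $\mathcal F_t(\Omega^t,0,0)=(0,2\pi_7F_{A^t})$ need not vanish. This term is supported in $\{t^{1/2}\le\varrho\le2t^{1/2}\}$, together with the region where $\Omega^t\neq\Omega_Z$. There $F_{A^t}$ is bounded and $\varrho\to0$, so its norm in $C^{0,\delta}_{-2}$ tends to zero.

For a smooth $\Spin(7)$-structure $\Omega'$, let $\epsilon(\Omega')$ be the norm of $\Omega'-\Omega^t$ in $C^4(U)$ plus its scale-invariant $C^{0,\delta}$ norm on $M$. The product $C^{1,\delta}_{-1}\times C^{1,\delta}_{-1}\to C^{0,\delta}_{-2}$ is bounded independently of $t$. So, with $\mathsf x=(\eta,a)$ small and $C$ independent of $t$,
\begin{align*}
\|\mathcal F_t(\Omega',0)\|&\le C\epsilon(\Omega')+o(1),\\
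\|d_{\mathsf x}\mathcal F_t(\Omega',\mathsf x)-\mathfrak L_t\|&\le C(\epsilon(\Omega')+\|\mathsf x\|).
\end{align*}
By Lemma \ref{right}, there is $\epsilon_0>0$, independent of $t$, such that
\[
\mathfrak f\longmapsto\mathfrak f-\mathcal F_t(\Omega',\mathsf R_t\mathfrak f)
\]
is a contraction of a fixed small ball whenever $t$ is small and $\epsilon(\Omega')<\epsilon_0$. Its fixed point gives a zero of $\mathcal F_t(\Omega',\cdot)$. By Proposition \ref{nonlinear}, we obtain an $\Omega'$-instanton with Fubini--Study singularities along a small displacement of $\Sigma$.

By \eqref{o1}, we can fix $t$ so small that $\epsilon(\tilde\Omega^t)<\epsilon_0$. Taking $\Omega'=\tilde\Omega^t$ proves {\bf a}, with $\Omega=\tilde\Omega^t$. For this $t$, the inequality $\epsilon(\Omega')<\epsilon_0$ holds on a $C^4$-neighborhood of $\tilde\Omega^t$. This proves {\bf b}.
\end{proof}

\end{document}
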